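\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\hd}[1]{\medskip\noindent{\bf #1}\ }
\newcommand{\qedd}{\hfill Q.E.D.\medskip}
\begin{document}
\title{Bridge numbers of composite knots in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Doll defined the bridge number $b_g$ of a knot relative to Heegaard surfaces of genus $g$, and raised the problem of extending Schubert's lower bound for connected sums to these invariants. We prove that $b_g(K_1\# K_2)\geq b_g(K_1)+b_g(K_2)-1$ for all knots in $S^3$ and all $g$. We also prove that the tunnel number of a sum of any number of knots is at least half the sum of their tunnel numbers.
\end{abstract}

{\bf Keywords}: Bridge number, connected sum, Reeb tree, tunnel number.

AMS Classification: 57K10, 57K30

\section{Introduction}

Let $K$ be a knot in $S^3$, and let $b\geq 1$. A $(g,b)$-position of $K$ is a Heegaard splitting $S^3=V\cup W$ of genus $g$ such that $K$ meets each of $V$ and $W$ in $b$ arcs which are simultaneously parallel into the boundary. The least such $b$ is the genus $g$ bridge number $b_g(K)$. Thus $b_0$ is the classical bridge number.

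The tunnel number $t(K)$ is the least number of arcs which must be drilled from the exterior $E(K)$ to leave a handlebody. Tubing the Heegaard surface along bridges gives the standard inequalities
$$b_{g+1}(K)\leq\max\{1,\,b_g(K)-1\},\qquad t(K)\leq g+b_g(K)-1. \eqno(1)$$

Schubert [Sb] showed that $b_0(K_1\#K_2)=b_0(K_1)+b_0(K_2)-1$. Doll [D] introduced $b_g$ and conjectured that the difficult half of this theorem, the lower bound, has a counterpart in every genus. He proved one for $g\leq 1$. A counterpart can be sought in two forms. In the first, the genus is divided between the summands, $g=g_1+g_2$. This fails already for $g=2$, as we recall in Section 6. The second form is the following.

\hd{Problem.} Is $b_g(K_1\#K_2)\geq b_g(K_1)+b_g(K_2)-1$ for every $g$?

\medskip
We answer this question without any hypothesis on the summands.

\hd{Theorem 1.} {\em For all knots $K_1,K_2$ in $S^3$ and all $g\geq 0$,
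$$b_g(K_1\#K_2)\geq b_g(K_1)+b_g(K_2)-1.$$
The inequality is strict if $g\geq 1$ and both $b_g(K_i)$ are at least $2$.}

\hd{Theorem 2.} {\em For all knots $K_1,\dots,K_n$ in $S^3$,
$$t(K_1\#\cdots\#K_n)\geq \tfrac12\bigl(t(K_1)+\cdots+t(K_n)\bigr).$$}

\hd{Comments on Theorems 1 and 2.}

(1) Taylor and Tomova [TT] obtained a bound of Schubert's type in every genus for summands whose exteriors contain no essential meridional surface. Such surfaces are the real difficulty: they allow the tunnel number to drop under connected sum, as Morimoto [Mo] discovered. For general summands and $g\geq2$, even the inequality $b_g(K_1\#K_2)\geq b_g(K_1)$ appears to be new.

(2) Schirmer [Sc] proved that $t(K_1\#K_2)\geq t(K_1)$, and Li [L] generalized this to satellites and their patterns. This gives Theorem 2 for $n=2$. For arbitrary $n$, the best constants known to us are those of Scharlemann and Schultens [SS1]: $1/3$ in general, and $2/5$ when there are no 2-bridge summands. Nogueira's examples [N] show that the constant cannot exceed $3/5$. We do not decide whether $1/2$ is optimal.

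(3) The elimination in Section 3 is in the spirit of Qiu's proof of Gordon's conjecture ([Q]; see also [QS]). There the summing sphere cuts the data into trees of disks, and each disk is marked by the side on which it lies. An outermost disk is paired with the first arc that crosses it. The two marks decide what the pair does, and the pair is then removed, the summands being modified separately. We carry out a similar elimination on the tree of level curves of a Morse function, with changes of the function in place of Qiu's band sums.

(4) Other ideas are borrowed as well. The number $\kappa$ below is a Morse-theoretic form of the net extent of [TT]. Our ghosts correspond to their ghost arcs, and the inequalities in Proposition 1 are parallel to their additivity theorem. The removal of inessential saddles is related to Schultens' proof of Schubert's theorem [Su]. Proposition 3 follows the idea, used in [SS2] and [Sc], of imitating a knot exterior by a solid torus.

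\medskip
Apart from (1), the proofs use only elementary Morse theory [Mi]. Section 2 reduces both theorems to three propositions.

\section{The outline of Theorems 1 and 2}

All manifolds are smooth and oriented. We write $c_i$ for the number of critical points of index $i$ of a Morse function.

\subsection{Axial functions}

\hd{Definition 2.1.1.} Let $L$ be a link in a closed connected 3-manifold $M$. A Morse function $F$ on $M$ is {\em axial} for $L$ if each component of $L$ has a tubular neighborhood, with cylindrical coordinates $(s,\rho,\theta)$, on which
$$F=f(s)+a(s)\rho^2.$$
Here $f$ is a Morse function on the circle, and $a$ is a nonzero constant near each critical point of $f$.

A minimum of $f$ is then a critical point of $F$ of index 0 or 2, and a maximum of $f$ is one of index 3 or 1. We call such a point {\em free} if its index is 0 or 3, and a {\em ghost} if its index is 1 or 2. Let $n_i$ be the number of critical points of index $i$ on $L$. Put
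$$\gamma(F)=1+c_1-c_0,\qquad \kappa(F)=(c_1-n_1)-(c_0-n_0).$$
So $\kappa$ involves only the critical points off $L$, and
$$\gamma=1+\kappa+n_1-n_0. \eqno(2)$$

The Morse inequalities give $\gamma\geq\dim H_1(M;\mathbb Q)$. Since $c_0+c_2=c_1+c_3$ and $n_0+n_2=n_1+n_3$, replacing $F$ by $-F$ changes neither $\gamma$ nor $\kappa$.

\hd{Lemma 2.1.2.} {\em Let $K$ be a knot in $S^3$.

(a) $K$ has a $(g,b)$-position if and only if it has an axial function without ghosts such that $\gamma=g$ and $n_0=b$. For this function $\kappa=g+b-1$.

(b) $K$ has a system of $t$ unknotting tunnels if and only if it has an axial function with $\gamma=t+1$ whose critical points on $K$ are one of index 0 and one of index 1. For this function $\kappa=t$.}

\hd{Proof.} A genus $g$ handlebody with $b$ trivial arcs consists of $b$ balls, each containing a diameter, and $g+b-1$ one-handles. A neighborhood of $K$ consists of a 0-handle and a 1-handle. These descriptions give the required functions.

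Conversely, choose a gradient-like field tangent to $K$, generic away from $K$, and rearrange the critical values in order of index. The middle level is a Heegaard surface of genus $\gamma$. In case (a), $K$ meets its two sides in diameters of distinct 0-handles and 3-handles. In case (b), $K$ is a core of the lower handlebody. \qedd

The next lemma lets us normalize and glue functions along a surface.

\hd{Lemma 2.1.3.} {\em Let $T$ be a closed surface. Let $F_0,F_1$ be functions of $(x,u)\in T\times[-1,1]$ with the same restriction $f$ to $u=0$. Suppose that $\partial_uF_0$ and $\partial_uF_1$ are nonzero and have the same sign at each critical point of $f$. Then $F_0$ can be changed in a thin neighborhood of $T\times\{0\}$, without creating critical points, so that it equals $F_1$ near $T\times\{0\}$. The same holds for a one-sided collar.}

\hd{Proof.} Take $F_0+\beta(u/\delta)(F_1-F_0)$, where $\delta$ is small and $\beta$ is a cutoff function with $|y\beta'(y)|$ uniformly small. Away from the critical set of $f$, the $x$-derivative is nonzero. Near that set, the $u$-derivative is close to a convex combination of $\partial_uF_0$ and $\partial_uF_1$. \qedd

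\hd{Definition 2.1.4.} Let $Z$ be a compact connected 3-manifold bounded by tori. A Morse function $F$ on $Z$ is {\em tame} if it has no critical point on $\partial Z$, and each boundary torus has coordinates $(s,\theta)$ in which $F$ restricts to a Morse function $f(s)$. Put $\kappa(F)=c_1-c_0$.

\medskip
Removing a thin tube about $L$ turns an axial function into a tame one with the same $\kappa$.

Conversely, let $F$ be tame. By Lemma 2.1.3 we may assume that $F=f(s)+u\nu(s)$ near $\partial Z$, where $u$ is the inward coordinate and $\nu$ is constant near each critical point of $f$. Attach solid tori whose meridians are the level circles, and extend $F$ by
$$f(s)+\delta(\rho^2-1)\nu(s),\qquad 0\leq\rho\leq1.$$
For small $\delta>0$ this is axial for the cores, and its only new critical points lie on the cores. We call it the {\em filling} of $F$. A minimum of $f$ gives index 0, and a maximum gives index 1, exactly when $F$ increases into $Z$ there.

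\hd{Lemma 2.1.5.} {\em Let $Z\subset E(K)$ have nonempty boundary. Let $F$ be a tame function on $Z$ whose boundary level circles have nonzero linking number with $K$. Then $\kappa(F)\geq0$.}

\hd{Proof.} Count the components of $\{F\leq y\}$ in which every loop has linking number zero with $K$. These components miss $\partial Z$.

The count does not change at a critical circle of $F|_{\partial Z}$, since a component that reaches such a circle already contains a parallel copy of it. The count rises by one at each point of index 0. It falls by at most one at a point of index 1, and it does not change at points of index 2 or 3. It begins and ends at zero. Hence $c_1\geq c_0$. \qedd

\subsection{The tree of level surfaces}

Let $F$ be a Morse function on $S^3$ with distinct critical values. Collapsing each component of each level set gives the Reeb graph $R$. It is a tree, because $S^3$ is simply connected. Each edge has a genus, namely that of the surfaces over it.

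The leaves of $R$ are the points of index 0 and 3. A point of index 1 or 2 is either trivalent or bivalent. At a trivalent vertex, two surfaces on one side join into one on the other, and the genera add. At a bivalent vertex the genus changes by one.

\hd{Definition 2.2.1.} Choose a {\em root} in the interior of an edge. Each vertex then has one {\em inward} edge, toward the root, and its other edges are {\em outward}. A bivalent vertex is {\em rising} if its outward edge has the larger genus, and {\em falling} otherwise.

\hd{Lemma 2.2.2.} {\em There are $2\gamma$ bivalent vertices, where $\gamma=1+c_1-c_0$. If the root edge has genus $h$, at most $\gamma-h$ of them are rising.}

\hd{Proof.} Since $R$ is a tree, each trivalent vertex of index 1 joins two different components of the sublevel set. So there are $c_0-1$ of these, and $\gamma$ bivalent vertices of index 1. The same argument applies to $-F$.

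At each vertex, subtract the genus of the inward edge from the total genus of the outward edges. The result is $1$ at a rising vertex, $-1$ at a falling vertex, $0$ at a leaf, and nonnegative at a trivalent vertex. The sum over all vertices telescopes to $-2h$. So the falling vertices outnumber the rising ones by at least $2h$. \qedd

\subsection{Outline of the proofs}

Let $K=K_1\#\cdots\#K_n$. There is a standard decomposition
$$E(K)=C\cup X_1\cup\cdots\cup X_n$$
along disjoint tori $T_i=\partial X_i$. Here $X_i\cong E(K_i)$, and $C$ is the product of a circle with a planar surface having $n+1$ boundary components. The circle fibers are meridians of $K$ and of each $K_i$.

\hd{Proposition 1.} {\em Let $F$ be axial for $K$. After an isotopy of the $T_i$, and a change of $F$ away from $K$ which preserves $\kappa$ and $\gamma$, the function $F$ is tame on each $X_i$, and its level circles on $T_i$ are meridians. The fillings $F_i$ of $F|_{X_i}$ are axial for $K_i\subset S^3$, and
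$$\sum_i\kappa(F_i)\leq\kappa(F),\qquad \sum_i\gamma(F_i)\leq\gamma(F).$$}

Even when $F$ has no ghosts, the $F_i$ may have many. The next two propositions deal with them in different ways.

\hd{Proposition 2.} {\em Let $F$ be axial for a knot $K\subset S^3$. Write $\kappa=\kappa(F)$, $\gamma=\gamma(F)$ and $\epsilon=\min\{\gamma,1\}$. Then
$$b_\gamma(K)\leq\max\{1,\,\kappa+1-\epsilon\},\qquad t(K)\leq\kappa+\gamma-\epsilon.$$}

\hd{Proposition 3.} {\em Let $F$ be axial for a knot $K\subset S^3$, with distinct critical values. Then there is an axial function $F'$ for an unknot $K'\subset S^3$ such that:

(a) $F$ and $F'$ have the same number of critical points of each index;

(b) some diffeomorphism $K\to K'$ carries $F|_K$ to $F'|_{K'}$ and preserves the indices of the critical points on the knots.}

\medskip
We now deduce the theorems from these propositions.

\hd{The proof of Theorem 1.} Let $K=K_1\#K_2$ and $b=b_g(K)$. Take $F$ as in Lemma 2.1.2(a), so that $\gamma(F)=g$ and $\kappa(F)=g+b-1$. Apply Proposition 1.

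{\em Step 1: $b_g(K_1)\leq b$.} After a small perturbation, the critical values of $F_2$ are distinct and the critical circles on $T_2$ have distinct heights. Apply Proposition 3 to $F_2$, and remove a thin tube about the unknot. This leaves a solid torus $X'$ with a tame function $F'$ such that $\kappa(F')=\kappa(F_2)$.

By Proposition 3(b), the critical circles on $\partial X'$ correspond to those on $\partial X_2$. They have the same cyclic order, the same order of heights, and the same signs of the inward derivative. Compose $F'$ with an increasing diffeomorphism of $\mathbb R$ so that corresponding heights agree. Then some diffeomorphism $\partial X'\to\partial X_2$ matches the two functions. Use it to replace $X_2$ by $X'$, and smooth the resulting function by Lemma 2.1.3.

The complement of $X_2$ in $S^3$ is a solid torus, in which $K$ is a core with $K_1$ tied in it locally. Its meridian is a level circle, and so is glued to a longitude of $X'$. The new manifold is therefore $S^3$, and $K$ has become $K_1$.

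The function is unchanged near the knot, and so is $\kappa$. By (2) and Lemma 2.1.2(a), $K_1$ has a $(g,b)$-position.

By symmetry $b_g(K_2)\leq b$. This proves the theorem if one of the $b_g(K_i)$ equals 1.

{\em Step 2.} Suppose that both $b_g(K_i)$ are at least 2. Write $\kappa_i,\gamma_i,\epsilon_i$ for the numbers attached to $F_i$. We have $0\leq\gamma_i\leq g$. By (1) and Proposition 2,
$$b_g(K_i)\leq b_{\gamma_i}(K_i)-(g-\gamma_i)\leq\kappa_i+1-\epsilon_i-(g-\gamma_i).$$
Add the two inequalities and use $\kappa_1+\kappa_2\leq g+b-1$. This gives
$$b_g(K_1)+b_g(K_2)\leq b+1-(g-\gamma_1-\gamma_2)-\epsilon_1-\epsilon_2.$$
The three subtracted terms are nonnegative, and they all vanish only if $g=0$. \qedd

\hd{The proof of Theorem 2.} Let $t=t(K_1\#\cdots\#K_n)$. Take $F$ as in Lemma 2.1.2(b) and apply Proposition 1. Then $\sum\kappa_i\leq t$ and $\sum\gamma_i\leq t+1$. The second inequality gives $\sum(\gamma_i-\epsilon_i)\leq t$. By Proposition 2,
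$$\sum_i t(K_i)\leq\sum_i\kappa_i+\sum_i(\gamma_i-\epsilon_i)\leq 2t.$$
\qedd

Propositions 1, 2 and 3 are proved in Sections 3, 4 and 5, respectively.

\section{The proof of Proposition 1}

\subsection{The elimination of one pair}

Let $T$ be a torus which misses the critical points of $F$. Choose a thin collar $T\times[-1,1]$ with coordinates $(x,u)$, and let $f=F|_T$. Mark each critical point $x$ of $f$ with the sign $\sigma(x)$ of $\partial_uF$. The mark records on which side of $T$ the function increases.

Let $z$ be a nondegenerate local minimum of $f$. Suppose that the level circles around $z$ grow until they meet a nondegenerate saddle $w$, which is the only critical point on its component of the level set. Put $c=f(w)$, and let $\Delta$ be the component of $\{f<c\}$ containing $z$.

For small $\eta_0>0$, the component of $f^{-1}[c-\eta_0,c+\eta_0]$ containing $w$ is a pair of pants. Its union $U$ with $\Delta$ is an annulus. The pair $(z,w)$ has {\em type I} if the two boundary circles of $U$ lie at different heights, and {\em type II} if both lie at height $c+\eta_0$.

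\hd{Lemma 3.1.1.} {\em $F$ can be changed in the collar, without changing $c_1-c_0$, so that $T$ still misses the critical points of $F$, the restriction $f$ is unchanged outside $U$, and:

(a) in type I, $f$ has no critical point in $U$;

(b) in type II, the critical set of $f$ in $U$ is one circle of nondegenerate minima.}

\hd{Proof.} {\em Step 1: making the marks agree.} Suppose that $\sigma(z)\neq\sigma(w)$. By Lemma 2.1.3 we may assume that
$$F=f(z)+|x|^2+\sigma(z)u$$
near $z$. Choose a function $k(u)$, uniformly close to $u$ and equal to $u$ outside a short interval, such that $k(0)=0$, $k'(0)<0$, and $k$ has exactly two critical points, both nondegenerate.

Replace $u$ by $k(u)$ in the formula for $F$, and cut off the change in the $x$-directions. This leaves $f$ unchanged and reverses $\sigma(z)$. It creates one critical point of index 0 and one of index 1, on opposite sides of $T$. So the total $c_1-c_0$ is preserved, although one unit of it passes across $T$.

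Now $z$ and $w$ have the same mark $\sigma=\pm1$. By Lemma 2.1.3 we may assume that $F=f(x)+\sigma u$ on $U\times[-r,r]$ for some $r>0$. Fix $\eta>0$ with $2\eta<\min\{\eta_0,\,c-f(z)\}$ and $12\eta<r$.

{\em Step 2: raising $z$.} Choose a function $\phi$ with $\phi'>0$ which is the identity near $c$ and has $\phi(f(z))>c-\eta$. Let $f_1$ equal $\phi\circ f$ on $\Delta$ and $f$ elsewhere. For $0\leq\lambda\leq1$, the only critical points of $f_\lambda=(1-\lambda)f+\lambda f_1$ in $U$ are the minimum $z$ and the saddle $w$.

Choose a generic cutoff $\lambda(u)$ which equals 1 for $|u|\leq r/2$ and 0 near $\pm r$. On $U\times[-r,r]$, replace $F$ by
$$\widetilde F=f_{\lambda(u)}(x)+\sigma u.$$
Any new critical point lies over $z$ or over $w$. There is none over $w$, since $\partial_u\widetilde F=\sigma$ there.

Over $z$, the local minima and maxima of $u\mapsto\widetilde F(z,u)$ give critical points of index 0 and 1, respectively. This function has derivative $\sigma$ at both ends of $[-r,r]$, so the two kinds occur equally often.

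{\em Step 3: removing the pair.} Let $U'\subset U$ be the component of $f_1^{-1}[c-2\eta,c+2\eta]$ containing $w$. It is an annulus containing $z$. Choose $f_2$ which equals $f_1$ outside $U'$ and near $\partial U'$, takes its values on $U'$ in $[c-2\eta,c+2\eta]$, and has the form required in (a) or (b). Then $|f_2-f_1|\leq4\eta$.

Let $\beta$ be supported in $(-r/2,r/2)$, with $\beta(0)=1$ and $|\beta'|\leq3/r$. Replace $\widetilde F$ by
$$\widetilde F+\beta(u)(f_2-f_1).$$
On $U'\times[-r/2,r/2]$ the $u$-derivative still has sign $\sigma$, because $12\eta/r<1$. So no critical point is created, and the restriction to $T$ is $f_2$. \qedd

Applying the lemma to $-F$ gives the same statement for local maxima. The critical points created in that case have indices 2 and 3.

\subsection{The induction}

The $T_i$ are joined to $\partial E(K)$ by disjoint annuli made of fibers of $C$. Isotope each $T_i$ along its annulus into the axial neighborhood of $K$, so that it contains a meridian which is a regular level circle of $F|_{T_i}$. After a small perturbation, $T_i$ misses the critical points of $F$, and $f=F|_{T_i}$ is Morse with distinct critical values. It still has a meridian as a level circle.

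The Reeb graph of $f$ consists of one cycle with trees attached. The circles over the cycle are the essential level circles, so they are meridians. Each leaf, together with the vertex adjacent to it, is a pair as in Section 3.1. At a trivalent vertex two edges leave on one side, up or down, and one leaves on the other. The pair has type I exactly when the leaf edge is one of the two.

Suppose that some trivalent vertex lies off the cycle, and take one farthest from it. This vertex carries two leaves, so at least one of them gives a pair of type I. Lemma 3.1.1(a) removes a pair of type I and does not change the slope of the essential level circles.

Repeat this until no pair of type I remains. Then every vertex off the cycle is a leaf attached directly to the cycle, and all pairs have type II. Apply Lemma 3.1.1(b) to each of them.

Now $T_i$ is foliated by level circles, all of them meridians, and the critical circles are nondegenerate. Do this for every $i$. Then $F$ is tame on $C$ and on each $X_i$. Neither $\kappa$ nor $\gamma$ has changed.

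\subsection{The two inequalities}

Let $F_C$ be the filling of $F|_C$. We have
$$\kappa(F)=\kappa(F_C)+\sum_i\kappa(F_i),$$
and $\kappa(F_C)\geq0$ by Lemma 2.1.5. This proves the first inequality.

At a critical circle on $T_i$, the function $F$ increases into exactly one of the two sides. So each minimum contributes to $n_0$ for exactly one of $F_i$ and $F_C$, and each maximum contributes to $n_1$ for exactly one of them. There are as many minima as maxima on $T_i$. Summing (2) over the $n+1$ pieces therefore gives
$$\gamma(F_C)+\sum_i\gamma(F_i)=\gamma(F)+n.$$
Filling all boundary tori of $C$ along fibers gives a manifold with first homology $\mathbb Z^n$. Hence $\gamma(F_C)\geq n$, which proves the second inequality. \qedd

\section{The proof of Proposition 2}

\subsection{Two ways to remove a ghost}

\hd{Lemma 4.1.1.} {\em A ghost can be made free by a change of $F$ in an arbitrarily small neighborhood of it. This preserves $\gamma$ and raises $\kappa$ by one.}

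\hd{Proof.} Replacing $F$ by $-F$ if necessary, assume that the ghost $p$ has index 2. Near $p$ we have $F=f(s)+a\rho^2$, where $f$ has a minimum and $a<0$ is constant.

Replace $a\rho^2$ by a uniformly close function of $\rho$ which equals $-a\rho^2$ near 0, equals $a\rho^2$ outside a short interval, and has exactly one critical point with $\rho>0$, a nondegenerate maximum. Cut off the change in the $s$-direction.

Now $p$ has index 0, and there is one new critical circle, off $K$. A small perturbation replaces this circle by a point of index 1 and a point of index 2. \qedd

\hd{Lemma 4.1.2.} {\em Let $p$ be a ghost of index 2. Suppose that one of the two arcs of $K$ leaving $p$ climbs to a free maximum $q$, and that the other climbs above the height $F(q)$. Then $p$ and $q$ can be removed without changing $\gamma$ or $\kappa$. The change is supported near an arc $J\subset K$ which starts just above height $F(q)$ on the second arc, passes through $p$, and ends just after $q$.}

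\hd{Proof.} The coefficient $a$ is negative near $p$ and $q$. At the other points of $J$ we have $f'\neq0$, so there we may alter $a$ in a thin tube without creating critical points. Thus we may assume that $a<0$ along $J$.

The initial point of $J$ is higher than $q$. So there is a function $\bar f\geq f$ on $J$ which has no critical point and equals $f$ near $\partial J$. Replace $F$ by
$$f(s)+\beta(\rho)\bigl(\bar f(s)-f(s)\bigr)+a(s)\rho^2,$$
where $\beta$ is a nonincreasing cutoff equal to 1 near 0.

The $\rho$-derivative is negative for $\rho>0$, and there is no critical point on $J$. So exactly $p$ and $q$ have disappeared. Their indices were 2 and 3. \qedd

\subsection{The induction}

Make the critical values of $F$ distinct. Root the tree $R$ in an edge of maximal genus $h$. By Lemma 2.2.2 there is a bivalent vertex if $\gamma\geq1$, so $h\geq\epsilon$.

We treat the vertices of this fixed tree one at a time, each after all the vertices beyond it. We maintain the following condition. Each untreated vertex, and each treated vertex adjacent to it or to the root, keeps a level surface with a product neighborhood over its inward edge. Once the vertex has been treated, the part of $S^3$ beyond that surface contains no ghost.

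We may {\em stretch} such an edge at any time. This means adding a constant to $F$ on one side of the product region and reparametrizing $F$ inside it. Stretching keeps the function axial and changes no index.

Let $p$ be the next vertex. If $p$ is not a ghost, do nothing. If $p$ is a rising ghost, apply Lemma 4.1.1.

Otherwise $p$ is a trivalent or falling ghost. Replacing $F$ by $-F$ for this step if necessary, assume that it has index 2. Two arcs of $K$ climb from $p$. If $p$ is trivalent, they enter the two different upper edges. If $p$ is falling, both enter the upper edge, which is outward. So at least one arc enters an outward edge.

This arc reaches a maximum $q$ of $K$ before it can come back. Thus $q$ lies in the part already treated, and is free. There are three cases.

\medskip
{\em Case 1. The other arc enters the inward edge.} Stretch that edge until the arc climbs above $F(q)$ within the product region. Apply Lemma 4.1.2. For the next step, use a level surface of the inward edge above the support of this change.

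{\em Case 2. The other arc enters an outward edge and reaches a different maximum.} That maximum is also free. Perturb the two heights to be different, call the lower maximum $q$, and apply Lemma 4.1.2.

{\em Case 3. The other arc also reaches $q$.} Then $p$ and $q$ are the only critical points on $K$, and we stop.

\medskip
In Cases 1 and 2 the condition above is maintained. No step changes $\gamma$.

Suppose that Case 3 occurs. Lemmas 4.1.1 and 2.1.2(a) give $b_\gamma(K)=1$. Lemma 2.1.2(b), applied to $-F$, gives $t(K)\leq\gamma-1$. Since $\kappa\geq0$ by Lemma 2.1.5, both assertions follow.

Otherwise we end with an axial function without ghosts. Let $m$ be the number of rising ghosts of the original function. The new value of $\kappa$ is $\kappa+m$, and $m\leq\gamma-h\leq\gamma-\epsilon$ by Lemma 2.2.2. By (2) and Lemma 2.1.2(a), $K$ has a $(\gamma,b)$-position with
$$b=\kappa+m+1-\gamma\leq\kappa+1-\epsilon.$$
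Finally, (1) gives $t(K)\leq\gamma+b-1\leq\kappa+\gamma-\epsilon$. \qedd

\section{The proof of Proposition 3}

\subsection{The inductive statement}

Root $R$ at a point whose level surface meets $K$. For a point $r$ inside an edge, let $\Sigma_r$ be the surface over $r$, and let $Y_r$ be the part of $S^3$ beyond it. At the root there are two such parts. Since $K$ meets the root surface, $K\cap Y_r$ has no closed component.

Working inward from the leaves, we construct a {\em model} of each $Y_r$. It consists of:

(i) a handlebody $H_r$ whose genus is that of $\Sigma_r$;

(ii) a Morse function on $H_r$ whose critical points correspond to those of $F|_{Y_r}$, with the same values and indices, and whose boundary value and normal direction are those of $F$ on $\Sigma_r$;

(iii) a family of arcs in $H_r$, simultaneously parallel into $\partial H_r$, along which the function is axial, and which is identified with $K\cap Y_r$ preserving heights and indices.

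The disjoint arcs in $\partial H_r$ to which the arcs of (iii) are parallel will be called {\em shadows}. In a connected surface, any two ordered families of $k$ disjoint oriented arcs are related by an ambient isotopy. So, when we glue a model to a surface, we can put its shadows wherever we like without changing the isotopy class of the gluing map.

At a leaf the model is a ball. It contains a diameter if the leaf lies on $K$, and no arc otherwise.

\subsection{Passing a vertex}

Let $p$ be a vertex which is not a leaf. Replacing $F$ by $-F$ for this step if necessary, assume that it has index 2. The corresponding part of $S^3$ is
$$Z=(\Sigma_-\times I)\cup(\hbox{a 2-handle along a curve } c),$$
with lower boundary $\Sigma_-$ and upper boundary $\Sigma_+$. The knot crosses $Z$ in monotone strands and, if $p\in K$, in one further arc through $p$.

We take a standard copy of $Z$. We represent the monotone strands by vertical arcs, and the arc through $p$ by the cocore of the 2-handle. The cocore is isotopic in $Z$ to a short arc of $\Sigma_-$ crossing $c$ once, with its ends extended vertically. We glue the models already built to the outward boundary components of $Z$, joining the arcs in the order prescribed by $K$. It remains to choose the gluings so that (i) and (iii) hold.

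\medskip
{\em Case 1. The inward boundary is $\Sigma_-$.} One or two handlebodies are attached along $\Sigma_+$. Seen from above, $Z$ adds a 1-handle to them, so the union is a handlebody.

If $p\in K$, the core of this 1-handle joins two different arcs. Place their shadows so that they end at the feet of the handle, and keep all other shadows away from the feet. The resulting arcs are parallel to disjoint arcs in $\Sigma_-$.

\medskip
{\em Case 2. The inward boundary is $\Sigma_+$, and it is connected.} One handlebody $H$ is attached along $\Sigma_-$. Glue it so that $c$ meets a meridian disk $D$ of $H$ in one point. Keep the arcs of $H$, and their disks of parallelism, away from $c\cup D$.

The union is a handlebody of genus one less, and the old arcs remain parallel into its boundary. If $p\in K$, the cocore is a new arc by itself. The disk $D$ shows that it is also parallel into the boundary, disjointly from the others.

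\medskip
{\em Case 3. $\Sigma_+=\Sigma_1\sqcup\Sigma_2$, and the inward boundary is $\Sigma_1$.} A handlebody $H_-$ is attached along $\Sigma_-$, and a handlebody $H_2$ along $\Sigma_2$.

Glue $H_-$ so that $c$ bounds a disk in it. This disk splits $H_-$ into handlebodies $A_1,A_2$ with the genera of $\Sigma_1,\Sigma_2$, and $H_-\cup Z$ is their interior connected sum. Glue $H_2$ so that $A_2\cup H_2\cong S^3$. The whole union is then a handlebody bounded by $\Sigma_1$.

Each new arc begins and ends on $\Sigma_1$. It runs alternately through arcs of $H_-$ and arcs of $H_2$, beginning and ending with arcs of $H_-$. The only exception is that, if $p\in K$, one first or last passage through $H_-$ is replaced by the cocore.

For each new arc, choose a short arc $\alpha$ in $\Sigma_-$, close to $c$ and on the $\Sigma_1$ side of it. For each of its visits to $H_2$, push a thin finger of $\alpha$ across $c$. Keep all these arcs and fingers disjoint.

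Use the fingertips, carried vertically to $\Sigma_2$, as the shadows of the arcs of $H_2$. Use the complementary subarcs of the $\alpha$'s as the shadows of the arcs of $H_-$. If $p\in K$, one of these subarcs represents the cocore instead. This is possible because the first and last subarcs of an $\alpha$ with fingers each cross $c$ exactly once.

Push the arcs of $H_-$ and $H_2$ onto their shadows. The new arcs become the $\alpha$'s with their ends extended vertically to $\Sigma_1$. After the fingers are retracted in $\Sigma_-$, they are parallel into $\Sigma_1$ through the product part of $Z$.

\subsection{The last gluing}

At the root we have two handlebodies of the same genus, each containing $k\geq1$ arcs. Glue them along a surface $\Sigma$ so as to obtain $S^3$.

Take a circle bounding a disk in $\Sigma$ and divide it into $2k$ arcs. Use these alternately as the shadows for the two handlebodies, in the cyclic order prescribed by $K$. The model arcs then form a knot $K'$ isotopic to this circle, hence an unknot. The model functions fit together to give an axial function $F'$. Properties (ii) and (iii) give assertions (a) and (b). \qedd

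This completes the proofs of Theorems 1 and 2.

\section{The genus cannot be divided}

The following example, a familiar one in the study of tunnel numbers, explains the form of Theorem 1. Let $K_1$ be a knot with $t(K_1)=1$ and $b_1(K_1)\geq2$; such knots exist by [MSY]. Let $K_2$ be a 2-bridge knot.

Take an axial function for $K_1$ as in Lemma 2.1.2(b), with $\gamma=2$. Take one for $K_2$ as in Lemma 2.1.2(a), with $\gamma=0$ and $n_0=2$. Remove small balls about the index 0 point on $K_1$ and about an index 3 point on $K_2$. Shift the second function by a constant and glue.

The result is axial for $K_1\#K_2$ and has $\gamma=2$. Its only ghost is a maximum lying between two free minima. By Lemma 4.1.2, applied to the negative of the function, the ghost cancels with the higher of these minima. Hence $b_2(K_1\#K_2)=1$.

On the other hand, $b_{g_1}(K_1)+b_{g_2}(K_2)-1\geq2$ whenever $g_1+g_2=2$. So the form of Schubert's bound with divided genus is false, while the inequality of Theorem 1 is an equality for this pair.

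\bigskip
\noindent{\bf References.}
\medskip

[D] H. Doll, A generalized bridge number for links in 3-manifolds, Math. Ann. 294 (1992), 701--717.

[L] T. Li, Heegaard genus, degree-one maps, and amalgamation of 3-manifolds, J. Topol. 15 (2022).

[Mi] J. Milnor, Lectures on the h-cobordism theorem, Princeton University Press, 1965.

[Mo] K. Morimoto, There are knots whose tunnel numbers go down under connected sum, Proc. Amer. Math. Soc. 123 (1995), 3527--3532.

[MSY] K. Morimoto, M. Sakuma and Y. Yokota, Examples of tunnel number one knots which have the property `$1+1=3$', Math. Proc. Cambridge Philos. Soc. 119 (1996), 113--118.

[N] J. M. Nogueira, Tunnel number degeneration under the connected sum of prime knots, Topology Appl. 160 (2013), 1017--1044.

[Q] R. Qiu, Stabilizations of reducible Heegaard splittings, arXiv:math/0409497.

[QS] R. Qiu and M. Scharlemann, A proof of the Gordon Conjecture, Adv. Math. 222 (2009), 2085--2106.

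[Sb] H. Schubert, \"Uber eine numerische Knoteninvariante, Math. Z. 61 (1954), 245--288.

[Sc] T. Schirmer, A lower bound on tunnel number degeneration, Algebr. Geom. Topol. 16 (2016), 1279--1308.

[SS1] M. Scharlemann and J. Schultens, Annuli in generalized Heegaard splittings and degeneration of tunnel number, Math. Ann. 317 (2000), 783--820.

[SS2] M. Scharlemann and J. Schultens, 3-manifolds with planar presentations and the width of satellite knots, Trans. Amer. Math. Soc. 358 (2006), 3781--3805.

[Su] J. Schultens, Additivity of bridge numbers of knots, Math. Proc. Cambridge Philos. Soc. 135 (2003), 539--544.

[TT] S. Taylor and M. Tomova, Additive invariants for knots, links and graphs in 3-manifolds, Geom. Topol. 22 (2018), 3235--3286.

\end{document}
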